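\documentclass[preprint,prl,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}{\mathsf{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title{Purely absolutely continuous electronic spectrum of the square
Thue-Morse lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the separable Thue-Morse lattice in two dimensions has purely
absolutely continuous spectrum for almost every configuration. Its electronic
states are therefore extended in the same spectral sense as those of a periodic
crystal, and there is no mobility edge. The result holds for every strength of
the potential and every ratio of the two hopping integrals. Two is the lowest
possible dimension, because the spectrum of the Thue-Morse chain has zero
measure. The proof rests on two properties of the chain. The logarithm of its
Landauer resistance follows a reflected random walk in the generation number,
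and its delay time is distributed so smoothly that reflections in the two
directions of the lattice cannot resonate.
\end{abstract}
\maketitle

Whether an electron can be delocalized in a deterministic aperiodic solid is an
old question, and the word ``extended'' has been used for it in several senses.
It may mean that the wave function at some particular energy does not decay, or
that the localization length is infinite. It may also mean that the spectrum is
purely absolutely continuous. This last property is the one enjoyed by periodic
crystals, and it is a statement about every state of the Hilbert space. In one
dimension it fails for aperiodic ergodic potentials taking finitely many values
\cite{kot}. In higher dimensions the usual test cases are separable lattices
built from substitution chains \cite{eve}. Damanik, Gorodetski and Solomyak
\cite{dgs} proved that the density of states of the square Fibonacci lattice is
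absolutely continuous for almost every pair of small couplings. Leclerc
\cite{lec} obtained power-law Fourier decay for the density of states of the
weakly coupled Fibonacci chain, so that its high convolution powers are
absolutely continuous. The density of states is an average over configurations,
however, and it does not determine the spectral type of an individual sample.

The Thue-Morse (TM) chain has long been regarded as unusually close to a
periodic system. Chakrabarti, Karmakar and Moitra \cite{cha} identified the
correlations which produce its extended states. Ghosh and Karmakar \cite{gho}
argued that all its states are extended. Their argument applies to the
eigenvalues of the periodic approximants, a countable dense subset of the
spectrum, and the conclusion does not carry over to the rest. The spectrum has
zero Lebesgue measure \cite{bel,bov}, and Liu, Qu and Yao \cite{lqy} found
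uncountably many energies in it at which the transfer matrices grow like a
stretched exponential. On the positive side, square-summable states are absent
for the symmetric sequence and for topologically generic configurations
\cite{del,hof}, and Liu and Lv \cite{liu} have recently proved that the spectrum
has Hausdorff dimension one. The chain thus misses absolute continuity only
narrowly. In this paper we show that one additional dimension makes the picture
of Ref.~\cite{gho} correct in the strict spectral sense, at all couplings and
for almost every sample. To our knowledge the spectral type of the planar TM
lattice has not been determined before.

Our method starts from the expansion of the transfer matrices in Pauli matrices
\cite{cha,gho} and from the fact that the difference of the two block matrices
has a fixed direction \cite{del,lqy}. In a suitable basis the renormalization
becomes a quadratic map of a hyperboloid. We first show that at most energies
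and most length scales the chain is almost transparent. The random walk which
governs this was introduced by Liu and Lv \cite{liu} in the regime of weak
reflection, and here it is followed through all regimes. Strong reflection
occurs at generation $n$ with a probability of roughly $n^{-1/2}$. For two chains
this gives the divergent series $\sum1/n$, so transparency alone does not settle
the planar problem. The main step is to prove that the delay time of a block is
smoothly distributed even when its transfer matrix is prescribed. Averaging over
the delay time, in the manner of Kaufman's proof of the projection theorem
\cite{kau}, then removes the resonances between the two chains. Finally we add
up the changes of the local density of states from scale to scale, a criterion
familiar from the theory of self-similar measures \cite{kit}.

The TM blocks of generation $n$ are defined by $\tau_0^\pm=\pm$ and
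$\tau_{n+1}^\pm=\tau_n^\pm\tau_n^\mp$. A configuration is a two-sided sequence
$\omega$ of signs all of whose finite parts occur in these blocks. The
configurations carry a unique translation invariant probability measure, and we
write $\av$ for the average. This measure is symmetric under $\omega\to-\omega$.
Each $\omega$ splits uniquely into blocks of generation $n$. The sequence
$\omega^{(n)}$ of their types has the same law as $\omega$, and the position of
the origin in its block is uniform and independent of $\omega^{(n)}$ \cite{que}.
The Hamiltonians of the chain and of the square lattice are
\begin{equation}
(H^V_\omega\psi)_l=\psi_{l+1}+\psi_{l-1}+V\omega_l\psi_l,\qquad
H=H^V_\omega\otimes1+t\,1\otimes H^{V'}_{\omega'} .
\label{ham}
\end{equation}
Our result is the following. \emph{For all real $V,V'\ne0$ and all $t>0$, the
spectrum of $H$ on $\ell^2(\mathbb Z^2)$ is purely absolutely continuous for
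almost every pair $(\omega,\omega')$ of independent configurations.}

Let $\mu_\omega$ be the spectral measure of the chain at site $0$, so that
$\nu=\av\mu_\omega$ is the density of states. Let $\mu'_{\omega'}$ be the same
measure for $tH^{V'}_{\omega'}$. The spectral measure of $H$ at the origin is
$\mu_\omega*\mu'_{\omega'}$. By translation invariance it suffices to prove that
this convolution is almost surely absolutely continuous. Our estimates concern
one chain at a time, and a fixed change of the unit of energy affects only their
constants. We therefore take $t=1$ and $V>0$.

We begin with the transfer matrices. The two global bands of Ref.~\cite{gho} are
the intervals on which $2\cos k=E-V^2/E$ has a solution $0<k<\pi$. There the
matrices of the blocks $\tau_1^\pm$ are
\[
(E\cos k-1)+E(\sigma_z\cos k-J)\mp V\sigma_x,\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Conjugation by a real exponential of $\sigma_x$, analytic in $E$, turns
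$\sigma_z\cos k-J$ into $-J\sin k$. In this basis the recursion
$M_{n+1}^\pm=M_n^\mp M_n^\pm$ gives
\begin{equation}
M_n^\pm=X_n+Y_nJ\pm B_n\varsigma_n,\qquad
(X_{n+1},Y_{n+1},B_{n+1})=(1-2Y_n^2,\;2X_nY_n,\;2B_nY_n),
\label{map}
\end{equation}
where $\varsigma_1=-\sigma_x$ and $\varsigma_{n+1}=J\varsigma_n$. The initial
values are $B_1=V$ and $X_1+iY_1=Ee^{-ik}-1=\sqrt{1+V^2}\,e^{i\phi}$. The angle
$\phi$ satisfies $d\phi/dE=1/\sin k$. It runs through $(0,\pi)$ in the lower band
and through $(\pi,2\pi)$ in the upper band, and
\begin{equation}
M_1^\pm=e^{\phi J/2}\bigl(\sqrt{1+V^2}\pm V\varsigma_1\bigr)e^{\phi J/2}.
\label{one}
\end{equation}

The point $P_n=(X_n,Y_n,B_n)$ lies on the surface
$\langle P,P\rangle=X^2+Y^2-B^2=1$. Apart from a quarter turn about the $B$ axis,
the map (\ref{map}) is $P\to2YP-(0,1,0)$. The changes $B\to-B$ and
$(X,Y)\to(-X,-Y)$ at most exchange the two block matrices and reverse their
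signs. They affect none of the averages below, and we identify points related by
them when we compare different energies.

Call a tangent vector timelike if its square in the form $\langle\,,\rangle$ is
positive. Write such a vector as $\lambda e$ with $\lambda>0$ and
$\langle e,e\rangle=1$, and complete $P,e$ to an orthogonal frame $(P,e,f)$ with
$\langle f,f\rangle=-1$. Let $(Y,y,z)$ be the $Y$ components of the three vectors
and $(B,\beta,b)$ their $B$ components, with $b>0$. Orthonormality gives
\begin{equation}
q^2:=1+z^2=Y^2+y^2,\qquad b^2=1+B^2+\beta^2,\qquad zb=YB+y\beta ,
\label{orth}
\end{equation}
where $q\ge1$. In the next generation, before the quarter turn, we have
\begin{equation}
\tilde P=YP-ye+zf,\quad \tilde e=\frac{yP+Ye}{q},\quad
\tilde f=\frac zq(YP-ye)+qf,\quad \tilde\lambda=2q\lambda .
\label{frame}
\end{equation}
Timelike vectors therefore remain timelike and at least double in length. For
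the chain we take $\lambda_ne_n=dP_n/d\phi$, and we call $\lambda_n$ the delay
time of generation $n$.

Equation (\ref{frame}) gives $\tilde\beta=(yB+Y\beta)/q$, with $\beta_1=0$. Also
$|Y_jY_{j+1}|=2|X_j|Y_j^2\le0.8$ when $B_j$ is small. Hence
\begin{equation}
|\beta_n|\le\sum_{j<n}|B_j|,\qquad
|\beta_n|\le C\bigl(\vartheta+0.9^{\,n-m}|\beta_m|\bigr),\qquad
|\beta_n|\le q_{n-1}+q_n .
\label{beta}
\end{equation}
The second bound assumes that $|B_j|\le\vartheta$ for $m\le j<n$, with
$\vartheta$ small. The third holds because the $X$ and $Y$ components of the unit
vector $e_n$ are at most $q_{n-1}$ and $q_n$ in modulus.

By Eq.~(\ref{one}), either block matrix satisfies $M_n^{-1}dM_n/d\phi=JW_n$. Here
$W_n=\frac12\sum T^{\mathsf T}T$ is positive, the sum being over the partial
products $T$ which precede the rotations. Comparison with Eq.~(\ref{map}) gives
$\det W_n=\lambda_n^2$ and $\tr W_n=2\lambda_nb_n$. So $\hat W_n=W_n/\lambda_n$ has
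its eigenvalues between $1/(2b_n)$ and $2b_n$, and it is determined by the frame.
Expanding the product we obtain, for complex $\kappa$ with $|\kappa|b_n\le1$,
\begin{equation}
M_n(\phi+\kappa/\lambda_n)=M_n(\phi)\bigl[1+\kappa J\hat W_n
+O(|\kappa|^2b_n^2)\bigr].
\label{dyson}
\end{equation}
Put $|B|=\sinh\chi$, so that $\|M_n\|=e^{\chi_n}$. Then
$\tr W_{n+1}\le(1+e^{2\chi_n})\tr W_n$, and consequently
\begin{equation}
\tr W_n\le C2^n\exp\Bigl(2\sum_{j<n}\chi_j\Bigr),\qquad
\sum_{j<n}\ln q_j\le2\sum_{j<n}\chi_j+C .
\label{sumq}
\end{equation}

Next we label the spectrum by the integrated density of states. Write
$X_n+iY_n=\cosh\chi_n\,e^{i\phi_n}$. The metric of the surface is
$\cosh^2\chi\,d\phi^2-d\chi^2$, and Eq.~(\ref{map}) gives
\begin{equation}
\phi_{n+1}=2\phi_n+\alpha_n,\qquad
\alpha_n=\arg\bigl(1-e^{-2i\phi_n}\tanh^2\chi_n\bigr),\qquad|\alpha_n|<\pi/2 .
\label{phase}
\end{equation}
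Thus $\theta=\lim2^{1-n}\phi_n$ is a continuous function of the initial point. Its
value at $P_n$ is $\theta_n=2^{n-1}\theta$. Every $\phi_n$ is monotone along
timelike curves, and so is $\theta$. On the circle $B=0$ we have $\theta=\phi$.
Joining a point to this circle by almost null timelike curves, and using
Eq.~(\ref{phase}), we find
\begin{equation}
|\theta_n-\phi_n|\le\min(|B_n|,\pi/2).
\label{close}
\end{equation}
As $E$ crosses the two bands, $\phi_n$ increases from $0$ to $2^n\pi$. This
accounts for all $2^n$ zeros of the trace polynomial $2X_n$, whose limiting
distribution is $\nu$. Hence $\theta/2\pi$ is the integrated density of states,
and $\theta$ is uniformly distributed under $\nu$. By the $j$th digit of an energy
we mean the first binary digit of $\theta_j/\pi$ modulo $1$. Under $\nu$ the digits
are independent fair bits.

We use the gap labelling theorem in the form that, for every $V$, the integrated
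density of states is rational in each gap \cite{bel,bbg}. A level set of $\theta$
with $\theta/\pi$ irrational therefore meets each circle $B=\text{const}$ in one
point. We call it a leaf. Two points of a leaf cannot be joined by a timelike
curve, since $\theta$ would then be constant on a short arc of an intermediate
circle. A leaf is thus a Lipschitz graph with $\cosh\chi\,|d\phi/d\chi|\le1$. The
map sends leaves into leaves. Moreover $Y\ne0$ on a leaf, because $Y=0$ implies
$\theta\in\pi\mathbb Z$.

Let a frame move so that $P$ stays on a leaf, and write
\[
\partial P=ae+cf,\qquad\partial e=-aP+\zeta f,\qquad\partial f=cP+\zeta e .
\]
Then $\partial z=Yc+y\zeta$, $\partial B=a\beta+cb$ and $\partial\beta=\zeta b-aB$.
Differentiation of Eq.~(\ref{frame}) yields
\begin{equation}
\tilde a=2qa+\frac{2yzc}q,\qquad \tilde c=\frac{2Yc}q,\qquad
\tilde\zeta=\frac{z\tilde a}q+\frac{Y\zeta+yc}{q^2}.
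\label{var}
\end{equation}
Leaves are not timelike, so $|a|\le|c|$ in every generation. It follows that
\begin{equation}
|\tilde c|\le2|c|,\quad \frac{\tilde c}{\tilde B}=\frac c{qB},\quad
|\tilde\zeta|\le|\zeta|+3|c|,\quad|\partial\ln q|\le|c|+|\zeta| ,
\label{hol}
\end{equation}
however large $B$ may be. Since $|\beta|<b$, the sign of $\partial B$ is that of $c$.
Along a leaf all the later $|B_j|$ therefore increase together with the initial
$|B|$.

We now turn to the Landauer resistance. A uniform chain of site energy $V^2/E$
has a rotation as its transfer matrix in our basis, so $B_n^2$ is the resistance
of a block placed between two such leads. From here on $N$ is a large power of
two. An energy is called \emph{regular} if $\theta/\pi$ is irrational and
$\theta_j$ is at least $N^{-4}$ away from $(\pi/2)\mathbb Z$ for all $j\le4N$. The
other energies have $\nu$-measure $O(N^{-3})$. Define
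\[
S_n=\sum_{j<n}\ln|2\sin\theta_j|,\qquad d_n=\max_{j\le n}S_j-S_n .
\]
\emph{For regular energies and $n\le3N$,}
\begin{equation}
N^{-11}e^{-d_n}\le\min(|B_n|,1)\le Ce^{-d_n}.
\label{depth}
\end{equation}

For the upper bound we first show that a leaf has slope
$|d\phi/d\chi|=O(|B|^{1/8})$ at small $B$. Along a leaf
$|dB_{j+1}|\le(2|Y_j|+C|B_j|)|dB_j|$, and the product of two consecutive factors is
less than $1.82^2$ while $B$ is small. So $B$ and $dB$ grow by at most $C\,1.82^l$
in $l\le\log_2(1/|B_j|)$ steps. Since $|d\alpha|\le C|B\,dB|$, Eq.~(\ref{phase})
gives
\[
|d\phi_j|\le2^{-l}|d\phi_{j+l}|+\sum_{l'<l}2^{-l'-1}|d\alpha_{j+l'}|
\le C\bigl(0.91^l+1.66^l|B_j|\bigr)|dB_j| .
\]
The largest permitted $l$ gives the stated slope.

Now measure length on leaves by $\sqrt{-\langle dP,dP\rangle}/|B|$. The map does
not increase this length, because
$\langle d\tilde P,d\tilde P\rangle=4Y^2\langle dP,dP\rangle+4\,dY^2$ and
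$\tilde B=2YB$. For $m\le n$, take the piece of leaf from a very small height $B^0$
up to $P_m$. Its length is at most $\int d\chi/\sinh\chi\le\ln(1/B^0)+C$. Its image
in generation $n$ starts at the height $B^0e^{S_n-S_m}[1+o(1)]$. By the slope
bound, the length of the image is at least
$\ln[\min(|B_n|,1)/B^0]-S_n+S_m-C$. Comparing the two lengths proves the upper
bound.

For the lower bound, Eq.~(\ref{close}) and regularity give
\begin{equation}
\ln|B_{j+1}/B_j|=\ln|2\sin\theta_j|+O(N^4|B_j|)\qquad
\text{if }|B_j|\le N^{-6}.
\label{step}
\end{equation}
Suppose $|B_n|\le N^{-6}$, and let $m<n$ be the last generation with
$|B_m|>N^{-6}$. Then $|Y_m|\le N^6|B_{m+1}|$ and
$Y_{m+1}^2\le B_{m+1}^2+4Y_m^2$. So $\theta_{m+1}$ is within $CN^6|B_{m+1}|$ of
$\pi\mathbb Z$, which forces $|B_{m+1}|\ge N^{-10}/C$. Summing Eq.~(\ref{step})
from $m+1$ onwards completes the proof of Eq.~(\ref{depth}).

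The walk $S_n$ is seldom near its maximum. For $m\le4N$ and $A\ge0$,
\begin{equation}
\nu(\text{regular},\ d_m\le A\mid\theta_m\bmod\pi)\le C(A+\ln N)/\sqrt m .
\label{ballot}
\end{equation}
Indeed, $S_m-S_{m-l}$ differs from $\sum_{j=m-l}^{m-1}\ln|\tan\theta_j|$ by two
boundary terms of size $O(\ln N)$. Given $\theta_{j+1}$, the two equally likely
values of $\theta_j$ give opposite values of $\ln|\tan\theta_j|$. The last sum is
therefore a martingale in $l$, and the size of each step is known in advance. Its
quadratic variation grows at least linearly, because $\ln|\tan\theta|$ and
$\ln|\tan2\theta|$ are never both small. Stop it when it falls below $-A-C\ln N$,
when it exceeds $\sqrt m$, or just before a step larger than $C\ln N$. Optional
stopping for the martingale bounds the probability of exceeding $\sqrt m$ by the
right side of Eq.~(\ref{ballot}). Optional stopping for its square gives the same
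bound for the probability of not being stopped at all. This proves
Eq.~(\ref{ballot}).

We must also control the rare generations of very large resistance. They are
finite pieces of the orbits studied in Ref.~\cite{lqy}. The open region $|Y|>1$,
$|X|>1/2$ is mapped into itself. No later $X_j$ vanishes there, so $\theta$ is
locally constant and no leaf enters the region. On a leaf, a generation with
$|B_j|\ge10$ consequently has either $|Y_j|\le1$ or $|X_j|\le1/2$.

Consider a run, that is, a maximal string of consecutive generations with
$|B_j|\ge10$. It begins with $|B|\le C$. By Eq.~(\ref{map}) the two cases alternate
in it, and $B_j^2\le|B_{j+2}|\le CB_j^2$. After $2l$ steps of a run, $\chi$ is thus
of order $2^l$. In a run $\phi_j$ is within $0.1$ of $k_j\pi/2$, where the integer
$k_j$ is alternately even and odd. Equation (\ref{phase}) forces
$k_{j+1}=2k_j\pm1$ for even $k_j$ and $k_{j+1}=2k_j$ for odd $k_j$. If a run starts
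at $m$ and lasts $2l$ steps, then $\theta_m$ modulo $\pi$ lies in one of $O(2^l)$
fixed intervals of length $O(4^{-l})$. By Eqs.~(\ref{depth}) and (\ref{ballot}),
the regular energies with such a run have measure $O(2^{-l}m^{-1/2}\ln N)$.

Outside the runs $\chi_j\le3$, and $\chi_j\le1/N$ unless $d_j\le C\ln N$. Summing
over $m$, $l$ and $j$, and using Eq.~(\ref{sumq}), we obtain
\begin{equation}
\int\min(Z,N)\,d\nu\le C\sqrt N\ln^2N,\qquad
Z=\sum_{j\le3N}(\chi_j+\ln q_j).
\label{Z}
\end{equation}
We also note that when $Z\le N$, all runs up to generation $3N$ have length
$O(\ln N)$.

We can now classify the energies at a given resolution. Let $K$ be the largest
power of two not exceeding $N^{2/5}$, and let $\epsilon$ be a small constant to be
fixed at the end. We write $A\prec A'$ if $A\le2^{C\epsilon K}A'$ for large $N$,
with $C$ independent of $\epsilon$. This notation absorbs all powers of $N$. Put
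$\eta_\iota=2^{-N-\iota K}$. For a given index $0\le\iota<N/K$ let
$w=\eta_{\iota-1}$, and let $n(E)$ be the first generation with
$\lambda_nw\ge2^{-5K}$. A regular energy is called \emph{good} if
\begin{equation}
Z\le N/10\quad\text{and}\quad
\sum_{j=n(E)-1}^{n(E)+8K}(\chi_j+\ln q_j)\le\epsilon K .
\label{good}
\end{equation}
It is called \emph{transparent} if $Z\le N^{2/3}/20$ and $|B_j|\le N^{-20}$
whenever $|j-N-\iota K|\le2N^{2/3}$. In that case Eq.~(\ref{beta}) gives
$\beta_j=O(N^{-20})$ for $|j-N-\iota K|\le N^{2/3}$, so transparent energies are
good. \emph{For large $N$,}
\begin{equation}
\max_\iota\nu(\text{not transparent})\le N^{-1/7},\qquad
\sum_\iota\nu(\text{not good})\le N^{1/9}.
\label{count}
\end{equation}

To prove the first bound, apply Azuma's inequality to the martingale above.
Outside a set of measure $O(N^{-3})$, the walk $S_j$ varies by at most
$N^{1/3}\ln^2N$ over the range $|j-N-\iota K|\le2N^{2/3}$. If $|B_j|>N^{-20}$
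somewhere in this range, then $d\le2N^{1/3}\ln^2N$ at its end. Equations
(\ref{ballot}) and (\ref{Z}) now bound the measure by $CN^{-1/6}\ln^2N$.

For the second bound, spread the weight $\chi_j+\ln q_j$ uniformly over the
interval $[\log_2\lambda_j,\log_2\lambda_{j+1}]$. This interval has length
$1+\log_2q_j$, and the density is at least $1/3$ if the length exceeds $2$. Suppose
the weight within distance $11K$ of $\log_2(2^{-5K}/w)$ is less than $\epsilon K$.
Then all the intervals belonging to the sum in Eq.~(\ref{good}) lie within that
distance, and the sum is less than $\epsilon K$. For an energy with $Z\le N/10$,
the condition can therefore fail for at most $CZ/(\epsilon K)$ indices $\iota$.
Equation (\ref{Z}) gives a total of $O(\epsilon^{-1}N^{1/10}\ln^2N)$, including the
energies with $Z>N/10$.

We come to the main step, the distribution of the delay time. Put $r=2^{-10K}$
and $L=A_0K^2$, where $A_0$ is a large fixed integer. Call an energy
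\emph{prepared} if $\sum_{j\le N/2}\chi_j\le N^{3/5}$ and there are generations
$m_l=m+lL\le N/2$, $l=0,\dots,7$, such that
\begin{equation}
\begin{gathered}
e^{-40K}\le|B_j|\le e^{-20K}\quad\text{for }j\in[m_0,m_3]\cup[m_4,m_7],\\
e^{-\epsilon K}\le\max_{m_3\le j\le m_4}|B_j|\le e^{-\epsilon K/2}.
\end{gathered}
\label{shape}
\end{equation}
Thus an episode of weak reflection separates two stretches of far weaker
reflection. The digits of the first stretch will randomize the strength of the
episode, and with it the delay time. The digits of the second will randomize the
final resistance without changing the delay time.

\emph{Almost every energy with respect to $\nu$ is prepared for all large $N$,
with a factor of two to spare in each bound.} For the sum of the $\chi_j$ this
follows from Eq.~(\ref{Z}) and the Borel-Cantelli lemma, since $N$ runs over
powers of two. For Eq.~(\ref{shape}) we use a theorem of Berkes, Liu and Wu
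\cite{blw}. Let a centred function of independent bits lie in $L^3$, and suppose
that resampling the $l$th bit changes it by an exponentially small amount in
$L^3$. Then its ergodic sums can be coupled to a Brownian motion with an error
which is almost surely $o(n^{1/3})$. The function $\ln|2\sin\theta|$ satisfies these
conditions. The variance per step is the mean of $\ln^2|\tan\theta|$, which is
$\pi^2/4$. The coupling error and the logarithmic error in Eq.~(\ref{depth}) are
both $o(K)$, so it suffices to treat Brownian motion.

Start a trial of duration $8L$ when the motion is at its running maximum, and
start each later trial at the first such time after the preceding one has ended.
A trial succeeds if the drop below its starting value stays within
$\epsilon K/20$ of the polygon with vertices
\[
(0,0),\ (L,30K),\ (4L,30K),\ (9L/2,3\epsilon K/4),\ (5L,30K),\ (8L,30K).
\]
Success implies Eq.~(\ref{shape}). The trials are independent, and by scaling
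their probability of success is positive and independent of $N$. Except with
probability $O(N^{-1/20})$, the maximum at time $N/4$ exceeds $N^{9/20}$ and no
trial begun by then raises it by more than $K\ln N$. There are then at least
$N^{1/25}$ trials, and the Borel-Cantelli lemma finishes the argument.

Fix $m$ and put $p=30K$. In each of the intervals $(m_2,m_3)$ and $(m_6,m_7)$
choose $\lfloor L/4p\rfloor$ digit positions, at least $3p$ apart from each other
and from the ends. We call these digits switches. A \emph{class} is a set of
energies in one band which agree in all the other digits. An energy is
\emph{admissible} if it is regular and prepared with this $m$. Write
$s_j=\ln|B_j|$ and $\ell_j=\ln\lambda_j$. \emph{There is a number $\Xi$, depending
on the class and having mean at most one, such that for every square of side $r$}
\begin{equation}
\nu\bigl(\text{admissible},\ (s_{m_7},\ell_{m_7})\in\text{square}\bigm|
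\text{class}\bigr)\prec\Xi\,r^2 .
\label{dens}
\end{equation}

We first check that switches have almost no influence on earlier generations. At
an admissible energy Eq.~(\ref{beta}) gives $\beta_j=O(e^{-20K})$ on
$[m_1,m_3]\cup[m_5,m_7]$. Take $j=m_2$ or $m_6$. By Eqs.~(\ref{dyson}) and
(\ref{close}), shifting $\phi$ by $\pm\kappa/\lambda_j$, with $\kappa$ a small
positive constant, changes $\theta_j$ by at least $\kappa/2$. The switches after
$j$ change $\theta_j$ by $O(2^{-p})$, so they move $\phi$ by less than
$1/\lambda_j$. Equation (\ref{dyson}) and Cauchy's estimate now show that the
frame, $s$ and $\ell$ at $m_1$ are independent of all switches up to $O(r^2)$. The
same holds for $d\phi/dE$. Likewise the data on $[m_1,m_5]$ are independent of the
second group of switches up to $O(r^2)$.

In $\ln|2\sin\theta_j|$, replace $\theta_j/\pi$ modulo $1$ by the midpoint of its
dyadic interval of length $2^{-p}$. Each term then depends on at most one switch.
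By Eqs.~(\ref{orth}) and (\ref{step}), the admissible energies of a class satisfy
\begin{equation}
\begin{aligned}
s_{m_3}&=\text{const}+\Sigma_1+O(r^2),&\quad\ell_{m_3}&=\text{const}+O(r^2),\\
s_{m_7}&=s_{m_5}+\text{const}+\Sigma_2+O(r^2),&\quad\ell_{m_7}&=\ell_{m_5}+O(r^2).
\end{aligned}
\label{sums}
\end{equation}
Here $\Sigma_1$ and $\Sigma_2$ are linear combinations of the switches of the first
and second groups. Their coefficients depend on disjoint sets of the other
digits, so they are independent and identically distributed.

With probability tending to one, a coefficient is within $r^2$ of the untruncated
effect $\Delta$ of one digit. For this comparison we continue the digits
indefinitely to the left by fair bits, and
\[
\Delta=\sum_{l\ge0}\ln\left|
\frac{\sin[2^{-l-1}(x+\pi+2\pi I_l)]}{\sin[2^{-l-1}(x+2\pi I_l)]}\right| .
\]
The later digits determine $x$, which is uniform in $(0,\pi)$, and $I_l$ is the
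integer formed by the $l$ preceding digits. For almost every choice of those
digits, $\Delta$ is analytic in $x$ and tends to $+\infty$ as $x\to0$. Its law is
therefore absolutely continuous. By the Riemann-Lebesgue lemma, the mean of
$|\cos(\xi\Delta/2)|$ is bounded away from one on $|\xi|\ge1$. The same follows for
the truncated coefficients $\Delta_l$ on $1\le|\xi|\le1/r$.

For $r'\ge r$, Esseen's inequality \cite{ess} bounds the conditional probability
that $\Sigma_1$ lies in any given interval of length $r'$ by
\[
Cr'\int_{|\xi|\le1/r}\prod_l|\cos(\xi\Delta_l/2)|\,d\xi .
\]
The product has about $A_0K/120$ factors, so the integral has bounded mean if
$A_0$ is large enough. The same holds independently for $\Sigma_2$. To prove
Eq.~(\ref{dens}), it remains to show that two admissible energies in the same
square have $|\Delta\Sigma_1|\prec r$ and $|\Delta\Sigma_2|\prec r$, where $\Delta$
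now denotes the difference between the two.

Give the second energy the same second group of switches as the first. This
changes its data on $[m_1,m_5]$ only by $O(r^2)$, and the two points $P_{m_3}$ now
lie on one leaf. Suppose $|\Delta s_{m_3}|\ge r$. Join the points along the leaf
with $s=s_{m_3}$ as parameter, and interpolate $\beta$ linearly. Initially
$\zeta=O(r)$ and $c=B[1+O(r)]$. At a point of this path let $\vartheta$ be the
largest $|B_j|$ on $[m_3,m_5]$. By monotonicity along leaves,
$e^{-\epsilon K}/2\le\vartheta\le2e^{-\epsilon K/2}$.

On $[m_3,m_5]$ both $\beta_j$ and $z_j$ are $O(\vartheta)$, and Eq.~(\ref{hol})
gives $c_j=B_j[1+O(N\vartheta)]$. Comparing the recursion (\ref{var}) for $\zeta$
with that for $\beta$, we find $\zeta_j=\beta_j+O(N^2\vartheta^2)$. Hence
$\partial z_j=Y_jc_j+y_j\zeta_j=z_j+O(N^2\vartheta^2)$.

The $z_j$ cannot all be much smaller than $\vartheta$. Up to $O(\vartheta^3)$ we
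have $z_j=B_j\sin\phi_j+\beta_j\cos\phi_j$,
$\beta_{j+1}=B_j\cos\phi_j+\beta_j\sin\phi_j$ and $B_{j+1}=2B_j\sin\phi_j$.
Eliminating $\beta_j$ gives
\[
B_j=z_{j+1}\cos\phi_j-z_j\sin\phi_j\cos2\phi_j+O(\vartheta^3).
\]
So $\sum z_j^2\ge\vartheta^2/3$, and therefore
\begin{equation}
\partial(\ell_{m_5}-\ell_{m_3})=\sum_{j=m_3}^{m_5-1}\frac{z_j\,\partial z_j}{q_j^2}
\ge\frac{\vartheta^2}4,\qquad\partial s_{m_5}=1+o(1).
\label{twist}
\end{equation}
For two energies in the same square, $\ell_{m_5}-\ell_{m_3}$ differs by $O(r)$.
Equation (\ref{twist}) gives $|\Delta s_{m_3}|\prec r$ and then
$|\Delta s_{m_5}|\prec r$. These bounds also hold if $|\Delta s_{m_3}|<r$, since the
estimate of $\partial s_{m_5}$ does not use $\zeta$. Equation (\ref{sums}) now bounds
$\Delta\Sigma_1$ and $\Delta\Sigma_2$, and Eq.~(\ref{dens}) is proved.

The smoothness gained in this way survives all later reflections. \emph{Suppose
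two good admissible energies of one class have the same $n=n(E)$ and
$|\Delta s_{m_7}|\le r$. Then}
\begin{equation}
\|\Delta(P_n,e_n,f_n)\|\prec r,\qquad|\Delta(\ell_n-\ell_{m_7})|\prec r .
\label{carry}
\end{equation}
Here $n>m_7$ because $Z\le N/10$. Join the two points $P_{m_7}$ along their common
leaf in unit time, interpolating $s$ and $\beta$ linearly. Initially $c/B$ and
$\zeta$ are $O(r)$. By Eq.~(\ref{hol}), $c_j=O(r)$ whenever $|B_j|<10$, and $|c_j|$
at most doubles at any other step. The runs along the path are no longer than
those of its upper end, so they have length $O(\ln N)$. Thus $a_j$, $c_j$,
$\zeta_j$ and $\partial\ln q_j$ are all $O(N^Cr)$. The frames at the two ends have
norm $\prec1$ in generation $n$, by Eqs.~(\ref{beta}) and (\ref{good}). Integration
along the path gives Eq.~(\ref{carry}).

Let us now translate these results into properties of the local density of
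states. Let $\Pi_\eta(x)=\eta/[\pi(x^2+\eta^2)]$ and $F_\eta=\mu_\omega*\Pi_\eta$, so
that $\pi F_\eta(x)$ is the imaginary part of the Green function at site $0$ and
energy $x+i\eta$. Real reference energies $E$ will be confined to a compact subset
of the open bands, on which the constants may depend.

For $\im\phi>0$ the matrices (\ref{one}) act as M\"obius maps of the upper
half-plane into itself. Take the solutions which decay to the left and to the
right, and evaluate them at the left end of the generation $n$ block containing
the origin. They are proportional to $(\gamma_-,1)$ and $(\gamma_+,1)$, with
$\gamma_-$ in the upper and $\gamma_+$ in the lower half-plane. These points are
the limits of the nested images of the half-planes under the blocks on the left
and under the inverse blocks on the right. They are analytic in $\phi$, and they
depend on the configuration only through $\omega^{(n)}$. Let $R$ be the larger of
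their hyperbolic distances from $i$ and $-i$.

Define $\kappa$ by $\phi(x+i\eta)=\phi(E)+\kappa/\lambda_n$. The transfer matrix from
the end of the block to the origin equals its value at $E$ multiplied on the right
by $1+O(|\kappa|b_n)$, by the expansion used for Eq.~(\ref{dyson}). This factor
moves $\gamma_\pm$ by a hyperbolic distance $O(e^R|\kappa|b_n)$. When that distance
is small, the Wronskian formula for the Green function gives
\begin{equation}
\pi F_\eta(x)=U_v(\kappa)\bigl[1+O(e^R|\kappa|b_n)\bigr],\qquad
U_v=\im\frac{(v_1\gamma_-+v_2)(v_1\gamma_++v_2)}{\gamma_+-\gamma_-}.
\label{green}
\end{equation}
The real vector $v$ is a row of that transfer matrix at $E$. It depends on
$\omega$ only through the type of the block and the position of the origin in it.
The function $U_v$ is positive and harmonic for $\im\kappa>0$, and it lies between
$e^{-CR}|v|^2/2$ and $e^{CR}|v|^2/2$. By the Schwarz-Pick lemma, $\ln U_v$ is
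Lipschitz in $\gamma_\pm$ for the hyperbolic metric.

Two estimates of $\gamma_\pm$ are needed. Let $\mathcal I(u)=\im(u_1\bar u_2)$ for
$u\in\mathbb C^2$. If $|\kappa|^2b_n^3/\im\kappa$ is small, Eq.~(\ref{dyson}) gives
$\mathcal I(M_nu)\ge\mathcal I(u)+|u|^2\im\kappa/(4b_n)$. A single block on each
side then ensures
\begin{equation}
e^R\le Cb_ne^{2\chi_n}/\im\kappa .
\label{bound}
\end{equation}
Suppose next that both block matrices are perturbed by at most $\delta$ in norm.
The increase of $\mathcal I$ persists when the perturbation is multiplied by any
complex number of modulus below $\im\kappa/(C\delta b_ne^{\chi_n})$, and
$\gamma_\pm$ depend analytically on this number. By the Schwarz-Pick lemma the
perturbation moves them by a hyperbolic distance
\begin{equation}
O\bigl(\delta\,b_ne^{\chi_n}/\im\kappa\bigr),
\label{stab}
\end{equation}
provided that this quantity is small.

Consider a transparent energy $E$ and a width $\eta_{\iota+1}\le\eta\le\eta_\iota$.
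Use the first generation with $\lambda_n\eta\ge N^{-10}$. For $|x-E|\le N\eta$ and
widths between $\eta$ and $2\eta$, both block matrices equal
$e^{(\phi_n+\kappa)J}+O(N^{-18})$. For the exact rotation $\gamma_\mp=\pm i$.
Equations (\ref{green}) and (\ref{stab}) show that $F$ is constant in this region
up to a factor $1+O(N^{-8})$. Repeated doubling of the width gives
\begin{equation}
F_\eta(x)=F_{\eta_{\iota+1}}(x)\bigl[1+O(N^{-7})\bigr]\quad\text{for }
|x-E|\le N\eta_{\iota+1},\ \eta_{\iota+1}\le\eta\le2\eta_\iota .
\label{flat}
\end{equation}

Consider next a good energy $E$, with $n=n(E)$, and the point $E+i\eta$ with
$\eta_{\iota+1}\le\eta\le w$. Let $n'$ be the last generation with
$\lambda_{n'}\eta\le2^{-20\epsilon K}$. Then $n\le n'\le n+7K$, and
$b_j\le3e^{\epsilon K}$ in this range by Eq.~(\ref{beta}). Equation (\ref{bound})
gives $e^R\prec1$ at the ends of all blocks of generation $n'$. From the nearest
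such end on either side, we reach the end of our generation $n$ block by crossing
at most one block of each intermediate generation. A block of generation $j$ does
not increase hyperbolic distances, and it moves $\pm i$ by at most
$2\chi_j+O(\eta\lambda_jb_j)$. By Eq.~(\ref{good}), $e^R\prec1$ also holds in
generation $n$. Hence
\begin{equation}
|v|^2\prec F_\eta(E)\prec|v|^2\qquad(\eta_{\iota+1}\le\eta\le w).
\label{size}
\end{equation}
For $|x-E|\le3w$ and the same widths we have $|\kappa|\prec2^{-5K}$ and
$1/\im\kappa\prec2^{7K}$. The Schwarz-Pick lemma gives $e^R\prec2^{2K}$ there, so
the relative error in Eq.~(\ref{green}) is $\prec2^{-3K}$.

We need a cutoff which keeps only prepared energies. Fix $N_0$ and a compact subset
of the open bands. Let $G$ consist of its energies which are prepared, with a
factor of two to spare, for all $N\ge N_0$. The measure $\nu(G)$ can be made
arbitrarily close to one. Put
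\[
\Psi_N(E)=\max\bigl\{0,\,1-2^{0.9N}\operatorname{dist}(E,G)\bigr\},\qquad
\rho_\iota=(\Psi_N\mu_\omega)*\Pi_{\eta_\iota}.
\]
By Eqs.~(\ref{dyson}) and (\ref{sumq}), moving an energy of $G$ by $2^{-0.9N}$
changes each $B_j$ with $j\le N/2$ by $O(2^{-N/3})$. So every energy in the support
of $\Psi_N$ is prepared. Moreover $\Psi_N$ varies so slowly that it commutes with
the smoothings used below, up to errors $O(2^{-N/20})$ in $L^1$.

Let $D=\delta_0-\Pi_{2(\eta_\iota-\eta_{\iota+1})}$, where $\delta_0$ is the unit mass
at zero. With $\eta=\eta_{\iota+1}$ and $\eta'=2\eta_\iota-\eta_{\iota+1}$ we have, up
to the errors just mentioned,
\[
\|D*\rho_{\iota+1}\|_1=2\int\Psi_N(E)\,d\mu_\omega(E)\int\Pi_\eta(x-E)
\Bigl(1-\frac{F_{\eta'}(x)}{F_\eta(x)}\Bigr)_+dx .
\]
The inner integral is at most one, and by Eq.~(\ref{flat}) it is $O(1/N)$ for
transparent $E$. Equation (\ref{count}) then gives
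\begin{equation}
\av\|D*\rho_{\iota+1}\|_1\le3N^{-1/7}.
\label{first}
\end{equation}

We next extract the main part of $\rho_{\iota+1}$. Let $\mathcal G$ be the set of
good energies in the support of $\Psi_N$, and put
\[
\mathcal X=\bigl\{x:\ \nu(\mathcal G\cap[x-w,x+w])\ge
2^{-\epsilon K}w\,(\nu*\Pi_w)(x)\bigr\}.
\]
Take a smooth function $\Phi\ge0$ of integral one supported in $[-\frac12,\frac12]$,
and a ceiling $T_0=2^{C_0\epsilon K}$. Define
\begin{equation}
h_x(u)=\Phi(u)\min\Bigl\{\frac{F_{\eta_{\iota+1}}(x+wu)}{F_w(x)},T_0\Bigr\},\qquad
g(E)=\int_{\mathcal X}\Psi_N(x)F_w(x)\,h_x\Bigl(\frac{E-x}w\Bigr)\frac{dx}w .
\label{prof}
\end{equation}
Without the ceiling and the restriction to $\mathcal X$, this would reproduce
$\rho_{\iota+1}$ up to $O(2^{-N/20})$.

Split $F_{\eta_{\iota+1}}$ into the contributions of $\mathcal G$ and of its
complement. At any point, the first is at most four times the value of
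$F_{\eta_{\iota+1}}$ at the nearest point of the closure of $\mathcal G$. By
Eq.~(\ref{size}) and Harnack's inequality, it stays below $T_0F_w(x)$ in the window
of each $x\in\mathcal X$, if the constant $C_0$ is large enough. The ceiling
therefore removes no more than the second contribution. By the definition of
$\mathcal X$, the windows outside $\mathcal X$ contain a mean mass
$O(2^{-\epsilon K})$ of the first contribution. Consequently
\begin{equation}
\av\|\rho_{\iota+1}-g\|_1\le\nu(\text{not good})+O(2^{-\epsilon K}).
\label{second}
\end{equation}

\emph{The profiles $h_x$ have no preferred frequency. Their Fourier transforms
satisfy}
\begin{equation}
Q(\xi):=\av\int_{\mathcal X}F_w(x)\,|\hat h_x(\xi)|^2dx\prec2^{-K/10}
\qquad\text{for }|\xi|\ge2^{3K/4}.
\label{third}
\end{equation}
Since $h_x$ has Lipschitz constant $\prec2^{2K}$, we need only consider
$|\xi|\le2^{3K}$.

Let $x=E+wu_0$ with $E\in\mathcal G$ and $|u_0|\le1$, and put
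$\Lambda=\lambda_nw\,d\phi/dE$ with $n=n(E)$. By Eq.~(\ref{green}), $h_x$ differs by
$O(2^{-2K})$ from
\begin{equation}
h^E(u)=\Phi(u)\min\Bigl\{
\frac{U_v\bigl(\Lambda(u_0+u+i2^{-2K})\bigr)}{U_v\bigl(\Lambda(u_0+i)\bigr)},
T_0\Bigr\}.
\label{model}
\end{equation}
Here $v$ may be normalized to unit length. The denominator and its inverse are then
$\prec1$. The integral of the numerator over $|u|\le\frac12$ is also $\prec1$,
because $U_v$ is positive and harmonic. As $U_v$ is a quadratic form in $v$, the map
$v\mapsto h^E\in L^1$ has Lipschitz constant $\prec1$. We may thus replace $v$ by one
of $O(2^{K/20})$ fixed unit vectors, with an error $\prec2^{-K/20}$ in $\hat h^E$.

The weight $F_w(x)$ is comparable, in the sense of $\prec$, to the unnormalized
$|v|^2$. The conditional mean of $|v|^2$ given $\omega^{(n)}$ depends only on the type
of one block, so it is at most twice the full mean. Hence the conditional mean of
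$F_w(x)$ is $\prec(\nu*\Pi_w)(x)$. We now average over
$E\in\mathcal G\cap[x-w,x+w]$ with respect to $\nu$ and use the definition of
$\mathcal X$. This gives
\begin{equation}
Q(\xi)\prec2^{-K/10}+\sum_v\int_{-1}^1du_0\int_{\mathcal G}
\av|\hat h^E(\xi)|^2\,d\nu(E),
\label{reduce}
\end{equation}
where $v$ runs over the fixed unit vectors and $\av$ now acts only on the sequence
of block types.

Fix $v$, $u_0$ and that sequence. At the cost of a factor $O(N^2)$, fix also $m$
and $n$, and then condition on a class. Divide the plane of $(s_{m_7},\ell_{m_7})$
into rectangles of sides $r$ and $2^{-K/2}$. The variable $s_{m_7}$ has a range
$O(K)$. So has $\ell_n$, by the definition of $n$ and Eq.~(\ref{good}). In view of
Eq.~(\ref{carry}), the number of rectangles which contain a good admissible energy
is $\prec2^{K/2}/r$.

Choose one such energy $E_*$ in each of these rectangles. Let $E$ be any other in
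the same rectangle, and put $\ell=\ell_{m_7}(E)-\ell_{m_7}(E_*)$. By
Eqs.~(\ref{carry}) and (\ref{dyson}), their block matrices at equal $\kappa$ differ
by $\prec2^{-10K}$ in the region used in Eq.~(\ref{model}). By Eq.~(\ref{stab}),
their functions $U_v$ agree there up to a factor $1+O(2^{-2K})$. The ratio of their
scale factors $\Lambda$ is $e^\ell$, with an error $\prec r$. Harnack's inequality
allows us to ignore the factor $e^\ell=1+O(2^{-K/2})$ in the denominator of
Eq.~(\ref{model}) and in the imaginary part of the argument of its numerator.
Therefore
\[
\bigl|h^E(u)-h^{E_*}\bigl(e^\ell(u+u_0)-u_0\bigr)\bigr|\prec2^{-K/2},\qquad
|\hat h^E(\xi)|^2\prec|\hat h^{E_*}(e^{-\ell}\xi)|^2+2^{-K}.
\]
Within a rectangle, then, all the profiles are dilations of a single function.

Cut the rectangle into squares of side $r$ and apply Eq.~(\ref{dens}). Across one
square, $|\hat h^{E_*}(e^{-\ell}\xi)|^2$ changes by $\prec|\xi|r\le2^{-7K}$, which can
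be absorbed in the term $2^{-K}$. By Plancherel's theorem the main term contributes
\[
\prec\Xi\,r\int_{-1}^1|\hat h^{E_*}(e^{-\ell}\xi)|^2d\ell\prec\Xi\,r/|\xi|
\]
for each rectangle. We sum over rectangles and average over classes. The integral
over $\mathcal G$ in Eq.~(\ref{reduce}) is then
$\prec2^{K/2}/|\xi|+2^{-K}\prec2^{-K/4}$. The sum over $v$ costs $2^{K/20}$, and
Eq.~(\ref{third}) follows.

We are ready to combine the two chains. Primes refer to the second one. Since
$\Pi_\eta*\Pi_{\eta'}=\Pi_{\eta+\eta'}$,
\[
\rho_{\iota+1}*\rho'_{\iota+1}-\rho_\iota*\rho'_\iota
=D*\rho_{\iota+1}*\rho'_{\iota+1}.
\]
With $\bar g=\rho_{\iota+1}-g$ and $\bar g'=\rho'_{\iota+1}-g'$, the right side equals
\begin{equation}
D*g*g'+\bar g*(D*\rho'_{\iota+1})+(D*\rho_{\iota+1})*\bar g'-D*\bar g*\bar g' .
\label{split}
\end{equation}
The two configurations are independent. By Eqs.~(\ref{count}), (\ref{first}) and
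(\ref{second}), the mean $L^1$ norms of the last three terms, summed over $\iota$,
are $O(N^{1/9-1/7})=O(N^{-2/63})$.

For the first term we measure energy in units of $w$. Then $D$ becomes a kernel
$D_w$ with $|\hat D_w(\xi)|\le\min(1,2^{1-K}|\xi|)$. The function $h_x*h'_{x'}$ is
supported in $[-1,1]$, so
\[
\|D_w*h_x*h'_{x'}\|_1\le2\|D_w*h_x*h'_{x'}\|_2+O(2^{-K}T_0^2).
\]
The weights $F_w$ and $F'_w$ have integral one. The Cauchy-Schwarz inequality and
Plancherel's theorem give
\[
\av\|D*g*g'\|_1\prec
\Bigl(\int|\hat D_w(\xi)|^2Q(\xi)Q'(\xi)\,d\xi\Bigr)^{1/2}+2^{-K}.
\]
The ceiling ensures that $Q\prec1$ and $\int Q'\,d\xi\prec1$. Together with
Eq.~(\ref{third}), the first of these bounds gives $|\hat D_w|^2Q\prec2^{-K/10}$ for
all $\xi$. Thus $\av\|D*g*g'\|_1\prec2^{-K/20}$. We now fix $\epsilon$ so small that
this is at most $2^{-K/40}$ and that the earlier requirements on $\epsilon$ are met.

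Let $\mathcal M_N=(\Psi_N\mu_\omega)*(\Psi'_N\mu'_{\omega'})$. Summation of
Eq.~(\ref{split}) over $0\le\iota<N/K$ yields
\begin{equation}
\av\bigl\|\mathcal M_N*(\Pi_{2^{1-2N}}-\Pi_{2^{1-N}})\bigr\|_1=O(N^{-2/63}),
\label{final}
\end{equation}
which is summable over powers of two. The positive measures $\mathcal M_N$ decrease
with $N$, so the total masses of $\mathcal M_N-\mathcal M_{2N}$ add up to at most
one. The functions $\mathcal M_N*\Pi_{2^{1-N}}$ therefore converge in $L^1$ for
almost every $(\omega,\omega')$. Their weak limit is the convolution of the
restrictions of $\mu_\omega$ and $\mu'_{\omega'}$ to the closures of $G$ and $G'$, and
this convolution is consequently absolutely continuous.

Finally let $G$ and $G'$ increase through sequences whose measures under $\nu$ and
$\nu'$ tend to one. Since $\av\mu_\omega=\nu$, their unions almost surely carry
$\mu_\omega$ and $\mu'_{\omega'}$. Hence $\mu_\omega*\mu'_{\omega'}$ is almost surely
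absolutely continuous, and the result stated after Eq.~(\ref{ham}) is proved.

Several consequences are immediate. By the Riemann-Lebesgue lemma, every wave packet
on the square lattice leaves every finite region as time tends to infinity, without
any averaging over time or configurations. The density of states of the lattice,
being an average of absolutely continuous measures, is absolutely continuous for all
couplings. A further convolution preserves absolute continuity, so additional
separable directions do not change the spectral type. For the chain itself, almost
every configuration has no square-summable eigenstate, since atoms of $\mu_\omega$
and $\mu'_{\omega'}$ would produce an atom of their convolution. The absence of
localization argued for in Ref.~\cite{gho} is thus contained in our result, for
typical configurations.

In summary, the separable TM lattice has only absolutely continuous states already in
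the plane, although the chains from which it is built have none. No change of the
potential strengths or of the hopping ratio produces a transition. The mechanism is
that strong reflections are rare, and that weak reflections in earlier generations
randomize the delay time and so detune the strong ones. Our proof covers almost every
pair of independent configurations. It does not decide the spectral type of special
samples, such as the one built from two symmetric TM sequences, nor that of
non-separable TM potentials.

\begin{thebibliography}{99}
\bibitem{kot} S. Kotani, Rev. Math. Phys. \textbf{1}, 129 (1989).
\bibitem{eve} S. Even-Dar Mandel and R. Lifshitz, Philos. Mag. \textbf{88}, 2261
(2008).
\bibitem{dgs} D. Damanik, A. Gorodetski, and B. Solomyak, Duke Math. J.
\textbf{164}, 1603 (2015).
\bibitem{lec} G. Leclerc, \emph{Fourier decay of equilibrium states and the
Fibonacci Hamiltonian}, arXiv:2507.23731.
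\bibitem{cha} A. Chakrabarti, S. N. Karmakar, and R. K. Moitra, Phys. Rev. Lett.
\textbf{74}, 1403 (1995).
\bibitem{gho} A. Ghosh and S. N. Karmakar, \emph{Physical nature of all the
electronic states in the Thue-Morse chain}, arXiv:cond-mat/9801043.
\bibitem{bel} J. Bellissard, in \emph{Number Theory and Physics}, Springer
Proceedings in Physics Vol.~47 (Springer, Berlin, 1990), p.~140.
\bibitem{bov} A. Bovier and J.-M. Ghez, Commun. Math. Phys. \textbf{158}, 45 (1993).
\bibitem{lqy} Q. Liu, Y. Qu, and X. Yao, \emph{``Mixed spectral nature'' of
Thue-Morse Hamiltonian}, arXiv:1512.08011.
\bibitem{del} F. Delyon and J. Peyri\`ere, J. Stat. Phys. \textbf{64}, 363 (1991).
\bibitem{hof} A. Hof, O. Knill, and B. Simon, Commun. Math. Phys. \textbf{174}, 149
(1995).
\bibitem{liu} Q. Liu and Y. Lv, \emph{The Hausdorff dimension of the spectrum of the
Thue-Morse Hamiltonian}, arXiv:2609.12782.
\bibitem{kau} R. Kaufman, Mathematika \textbf{15}, 153 (1968).
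\bibitem{kit} S. Kittle, \emph{Absolutely continuous self-similar measures with
exponential separation}, arXiv:2103.12684.
\bibitem{que} M. Queff\'elec, \emph{Substitution Dynamical Systems: Spectral
Analysis}, Lecture Notes in Mathematics Vol.~1294, 2nd ed. (Springer, Berlin, 2010).
\bibitem{bbg} J. Bellissard, A. Bovier, and J.-M. Ghez, Rev. Math. Phys. \textbf{4},
1 (1992).
\bibitem{blw} I. Berkes, W. Liu, and W. B. Wu, Ann. Probab. \textbf{42}, 794 (2014),
Corollary 2.1 and Example 2.1.
\bibitem{ess} C. G. Esseen, Z. Wahrscheinlichkeitstheorie verw. Geb. \textbf{5}, 210
(1966).
\end{thebibliography}
\end{document}
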